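\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}
\hypersetup{colorlinks=true}

\title{Fundamental groups of non-lc loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E30; Secondary 14F35, 14J45.}
\keywords{connectedness principle, fundamental groups, non-lc loci,
Fano contractions, quasi-log schemes}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Nlc}{\operatorname{Nlc}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\Nqklt}{\operatorname{Nqklt}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
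\newtheorem{notation}[thm]{Notation}
\newtheorem{step}{Step}

\begin{document}

\begin{abstract}
We extend the Koll\'ar--Shokurov connectedness principle to
fundamental groups. If a projective pair $(X,\Delta)$ is not log
canonical and $-(K_X+\Delta)$ is nef, then its non-lc locus and its
non-klt locus have the same topological fundamental group as $X$.
The same is true on the fibers of a projective morphism. It follows that
the fibers of log canonical, semi-log canonical, and quasi-log canonical
Fano contractions are simply connected, and so are Nadel's
multiplier ideal subschemes of Fano manifolds.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The connectedness principle of Koll\'ar and Shokurov controls the
connected components of the locus where a pair $(X,\Delta)$ has bad
singularities, provided that $-(K_X+\Delta)$ is positive.
Our main theorem determines the fundamental group of this locus.

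\begin{thm}[Main theorem]\label{thm-main}
Let $X$ be a normal variety and let $\Delta$ be an effective
$\mathbb R$-divisor on $X$ with $K_X+\Delta$ $\mathbb R$-Cartier.
Let $\pi\colon X\to S$ be a projective morphism to a scheme such that
$-(K_X+\Delta)$ is $\pi$-nef. Let $F$ be a connected component of a
fiber of $\pi$, and assume that $F$ meets the non-lc locus
$\Nlc(X,\Delta)$.

Let $V$ be the union of $\Nlc(X,\Delta)$ and any collection of lc
centers of $(X,\Delta)$, for instance $V=\Nlc(X,\Delta)$ or
$V=\Nklt(X,\Delta)$. Then $V\cap F$ is connected, and the inclusion
induces an isomorphism of topological fundamental groups
$$
\pi_1(V\cap F)\overset{\simeq}{\longrightarrow}\pi_1(F).
$$
\end{thm}

We stress that $-(K_X+\Delta)$ need not be big. The theorem becomes
false if we drop the nefness, if we only assume that $F$ meets the
non-klt locus, or if we replace $\pi_1$ with $\pi_2$
(Examples \ref{ex-hyp} and \ref{ex-pi2}). Under the hypotheses of the
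classical connectedness principle, we get:

\begin{thm}[Connectedness principle for $\pi_1$]\label{thm-big}
Let $X$ be a normal variety and let $\Delta$ be an effective
$\mathbb R$-divisor on $X$ with $K_X+\Delta$ $\mathbb R$-Cartier.
Let $\pi\colon X\to S$ be a projective morphism to a scheme such that
$-(K_X+\Delta)$ is $\pi$-nef and $\pi$-big, and let $F$ be a connected
component of a fiber of $\pi$.
\begin{itemize}
\item[(i)] If $F$ meets $\Nklt(X,\Delta)$, then $\Nklt(X,\Delta)\cap F$
is connected and $\pi_1(\Nklt(X,\Delta)\cap F)\to\pi_1(F)$ is an
isomorphism.
\item[(ii)] Otherwise, $F$ is simply connected.
\end{itemize}
\end{thm}

The connectedness in (i) is the theorem of Shokurov and Koll\'ar
(\cite[5.7]{shokurov}, \cite[Theorem 17.4]{flips}). For nef
$-(K_X+\Delta)$, the connected components of the non-klt locus were
studied by Hacon--Han \cite{hacon-han}, Birkar \cite{birkar}, and
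Filipazzi--Svaldi \cite{filipazzi-svaldi}. Part (ii) is essentially due
to Takayama (\cite{takayama1}, \cite{takayama2}); we state it because it
is a part of our induction. When $S$ is a point, the {\em{surjectivity}}
in (i) goes back to Hacon--M\textsuperscript{c}Kernan
(\cite[Corollary 1.4]{hacon-mckernan}). As far as we know, the
{\em{injectivity}} was open even for Fano manifolds. For example, Nadel
\cite{nadel} showed that his multiplier ideal subschemes are connected.
We can now say more:

\begin{cor}\label{cor-nadel}
Let $X$ be a smooth projective variety and let $h$ be a singular
hermitian metric on $-K_X$ whose curvature current dominates a K\"ahler
form. Assume that the zero set $V$ of the multiplier ideal sheaf
$\mathcal J(h)$ is not empty. Then $V$ is connected and
$\pi_1(V)\simeq\pi_1(X)$. In particular, $V$ is simply connected if $X$
is a Fano manifold.
\end{cor}

In the ample case, we can allow reducible and non-normal schemes.

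\begin{thm}[Relative quasi-log Fano schemes]\label{thm-qlog}
Let $[X,\omega]$ be a quasi-log scheme and let $\pi\colon X\to S$ be a
projective morphism of schemes such that $-\omega$ is $\pi$-ample.
Let $F$ be a connected component of a fiber of $\pi$, and let $V$ be
the union of $X_{-\infty}$ and any collection of qlc strata.
\begin{itemize}
\item[(i)] If $F$ meets $V$, then $V\cap F$ is connected and
$\pi_1(V\cap F)\to\pi_1(F)$ is an isomorphism.
\item[(ii)] If $F$ does not meet $X_{-\infty}$, then $F$ is simply
connected.
\end{itemize}
\end{thm}

Takayama \cite{takayama2} proved that Fano contractions of klt pairs
preserve the fundamental group. Theorem \ref{thm-qlog} settles the
corresponding problem for log canonical pairs.

\begin{cor}[Fano contractions]\label{cor-contraction}
Let $\pi\colon X\to S$ be a projective surjective morphism with
connected fibers between connected schemes. Assume either that
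$(X,\Delta)$ is a log canonical or semi-log canonical pair with
$-(K_X+\Delta)$ $\pi$-ample, or that $[X,\omega]$ is a quasi-log
canonical pair with $-\omega$ $\pi$-ample. Then every fiber of $\pi$ is
simply connected, and $\pi_1(X)\to\pi_1(S)$ is an isomorphism.
\end{cor}

When $S$ is a point, Corollary \ref{cor-contraction} is due to Kento
Fujita for lc pairs (\cite[Theorem 6.1]{fujino-pullback}), to
Fujino--Liu for semi-log canonical pairs (\cite{fujino-liu}), and to
Fujino for quasi-log canonical pairs
(\cite[Theorem 1.6]{fujino-subadjunction}). We use the first of these
three results. For general $S$, the fibers were known to be rationally
chain connected (\cite[Theorem 1.14]{fujino-mori}). This does not bound
their fundamental groups, since the fibers may be reducible and
non-normal. Unlike klt flips, log canonical flips can change the
fundamental group (Example \ref{ex-flip}).

We prove Theorems \ref{thm-main} and \ref{thm-big} together by
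induction. The proof combines three known ideas. We exhaust a fiber by
adding divisors pulled back from the base, as in \cite{hacon-mckernan}
and \cite[Theorem 1.14]{fujino-mori}. We follow the topology of a
boundary along a minimal model program whose rays are positive on that
boundary; this was done for connected components in \cite{hacon-han},
\cite{birkar}, and \cite{filipazzi-svaldi}, and for dual complexes in
\cite{dfkx} and \cite{kollar-xu}. Finally, we attach strata one by one by
subadjunction and the van Kampen theorem, as in \cite{fujino-liu}.
The main new step is Proposition \ref{prop-key}.

The base field is $\mathbb C$. Our references for the minimal model
program and for quasi-log schemes are \cite{kollar-mori} and
\cite{fujino-foundations}.

\section{Preliminaries}\label{sec2}

\begin{notation}[Schemes and topology]\label{not-schemes}
Schemes are separated and of finite type over $\mathbb C$, and varieties
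are integral schemes. Points are closed points. Topological notions refer
to the Euclidean topology, except that a {\em{closed subset}} of a scheme
is always Zariski closed. Connected spaces are nonempty, and simply
connected spaces are connected. Given a morphism $\pi\colon X\to S$, a
point $s\in S$, and a closed subset $V\subset X$, we write
$V_s=V\cap\pi^{-1}(s)$.
\end{notation}

\begin{notation}[Pairs]\label{not-pairs}
A {\em{pair}} $(X,\Delta)$ consists of a normal variety $X$ and an
effective $\mathbb R$-divisor $\Delta$ such that $K_X+\Delta$ is
$\mathbb R$-Cartier. The coefficients of $\Delta$ may exceed one. The
discrepancy of a prime divisor $P$ over $X$ is denoted by
$a(P,X,\Delta)$. The closed subset $\Nlc(X,\Delta)$
(resp.~$\Nklt(X,\Delta)$) is the union of the centers of all $P$ with
$a(P,X,\Delta)<-1$ (resp.~$\leq-1$). An {\em{lc center}} is the center
of some $P$ with $a(P,X,\Delta)=-1$, provided that it is not contained
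in $\Nlc(X,\Delta)$. An {\em{lc stratum}} is an lc center or $X$ itself.
There are only finitely many lc strata.

We call a closed subset of $X$ {\em{admissible}} for $(X,\Delta)$ if it
is the union of $\Nlc(X,\Delta)$ and a possibly empty collection of lc
strata.
\end{notation}

\begin{rem}\label{rem-effective}
An effective $\mathbb R$-Cartier $\mathbb R$-divisor $D$ on a normal
variety is a positive linear combination of effective Cartier divisors
with the same support as $D$. Indeed, the $\mathbb R$-Cartier divisors
form a rational subspace of the space of $\mathbb R$-divisors supported
in $\Supp D$. Hence, if $C\not\subset\Supp D$ is a subvariety, then
$D|_C$ is effective, and it is nonzero exactly when $C$ meets $\Supp D$.
\end{rem}

\begin{lem}\label{lem-perturb}
Let $(X,\Delta)$ be a pair and let $D$ be an effective
$\mathbb R$-Cartier $\mathbb R$-divisor on $X$. For
$0<\varepsilon\ll1$, we have
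$\Nklt(X,\Delta+\varepsilon D)=\Nklt(X,\Delta)$. If moreover
$\Nklt(X,\Delta)\subset\Supp D$, then this set is equal to
$\Nlc(X,\Delta+\varepsilon D)$.
\end{lem}

\begin{proof}
The first assertion can be read off from a log resolution of
$(X,\Delta+D)$. For the second one, let $a(P,X,\Delta)\leq-1$. The
center of $P$ lies in $\Supp D$. So we have
$a(P,X,\Delta+\varepsilon D)<-1$.
\end{proof}

We need the following three results.

\begin{thm}[{Lc modifications,
\cite[Theorem 1.3 and Remark 3.4]{fujino-hashizume}}]\label{thm-lcmod}
Let $(X,\Delta)$ be a pair. Then there are a projective birational
morphism $g\colon Y\to X$, an lc pair $(Y,B)$, and an effective
$\mathbb R$-Cartier $\mathbb R$-divisor $G$ on $Y$ such that
$$
K_Y+B+G=g^*(K_X+\Delta)\quad\text{and}\quad
\Exc(g)\subset\Supp G\subset\lfloor B\rfloor.
$$
\end{thm}

In Theorem \ref{thm-lcmod}, every component of $G$ has discrepancy less
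than $-1$ with respect to $(X,\Delta)$. If $y\notin\Supp G$, then $g$ is
an isomorphism over a neighborhood of $g(y)$, and $(X,\Delta)$ is lc at
$g(y)$. Therefore $\Supp G=g^{-1}(\Nlc(X,\Delta))$, and $g$ is an
isomorphism over $X\setminus\Nlc(X,\Delta)$.

\begin{thm}[{Hashizume--Hu,
\cite[Theorems 1.5 and 1.7]{hashizume-hu}}]\label{thm-mmp}
Let $Y\to S$ be a projective morphism of normal quasi-projective
varieties and let $(Y,B)$ be an lc pair, not necessarily
$\mathbb Q$-factorial. Let $A$ and $A'$ be effective ample
$\mathbb R$-divisors such that $(Y,B+A+A')$ is lc and $K_Y+B+A+A'$ is
nef over $S$. Put $\Theta=B+A$. Then there is a finite
$(K_Y+\Theta)$-minimal model program over $S$ with scaling of $A'$,
$$
(Y,\Theta)=(Y_0,\Theta_0)\dashrightarrow(Y_1,\Theta_1)
\dashrightarrow\cdots\dashrightarrow(Y_l,\Theta_l),
$$
such that one of the following holds.
\begin{itemize}
\item[(1)] $K_{Y_l}+\Theta_l$ is nef over $S$.
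\item[(2)] There is a contraction $\varphi\colon Y_l\to Z$ over $S$ onto
a normal variety such that $\dim Z<\dim Y_l$, $\rho(Y_l/Z)=1$, and
$-(K_{Y_l}+\Theta_l)$ is $\varphi$-ample.
\end{itemize}
\end{thm}

Let us spell out what a step of this program is
(see \cite[Section 4.9]{fujino-foundations}). Each $(Y_i,\Theta_i)$ is
an lc pair which is projective over $S$, and $\Theta_i$ and $A'_i$ denote
the push-forwards of $\Theta$ and $A'$. For $i<l$, we have projective
birational morphisms over $S$
$$
\xymatrix{
Y_i\ar@{-->}[rr]\ar[dr]_{\varphi_i}&&Y_{i+1}\ar[dl]^{\varphi_i^+}\\
&Z_i&
}
$$
onto a normal variety $Z_i$, where $\varphi_i^+$ is small and is
possibly an isomorphism. The divisor $-(K_{Y_i}+\Theta_i)$ is
$\varphi_i$-ample, and $K_{Y_{i+1}}+\Theta_{i+1}$ is
$\varphi_i^+$-ample. By the definition of scaling and the contraction
theorem,
\begin{equation}\label{eq-scaling}
K_{Y_i}+\Theta_i+\tau_iA'_i\sim_{\mathbb R}\varphi_i^*D_i
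\end{equation}
for some $\tau_i>0$ and some $\mathbb R$-Cartier divisor $D_i$ on $Z_i$.
Discrepancies do not decrease in any step.

\begin{thm}[{Fujita, see
\cite[Theorem 6.1]{fujino-pullback}}]\label{thm-fujita}
If $(X,\Delta)$ is a projective lc pair and $-(K_X+\Delta)$ is ample,
then $\pi_1(X)$ is trivial.
\end{thm}

Our induction runs over the following number.

\begin{defn}[Weight]\label{def-weight}
Let $\pi\colon X\to S$ be a morphism from a variety to a scheme. Its
{\em{weight}} is
$$
w(X/S)=
\begin{cases}
2\dim X&\text{if $\pi(X)$ is a point},\\
2\dim X-1&\text{otherwise}.
\end{cases}
$$
We say that a theorem {\em{holds in weight less than $w$}} if it holds
whenever $w(X/S)<w$.
\end{defn}

The weight does not change if we normalize $X$, if we take the Stein
factorization of a proper $\pi$, or if we shrink $S$ around a point of
$\pi(X)$.

\section{Lefschetz pairs}\label{sec3}

This section contains the topology that we use. Every scheme can be
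triangulated in such a way that a given closed subset is a subcomplex
(\cite{lojasiewicz}). In particular, schemes are locally contractible,
and a closed subset is a deformation retract of an open neighborhood.

\begin{defn}\label{def-lefschetz}
A morphism of schemes is a {\em{$\Pi$-equivalence}} if it induces a
bijection on connected components and an isomorphism on $\pi_1$ for
every base point.

Let $B$ be a closed subset of a scheme $A$. We call $(A,B)$ a
{\em{Lefschetz pair}} if, for each connected component $F$ of $A$,
either $B\cap F\to F$ is a $\Pi$-equivalence, or $B\cap F=\emptyset$ and
$F$ is simply connected.
\end{defn}

Thus Theorem \ref{thm-big} says exactly that $(X_s,\Nklt(X,\Delta)_s)$
is a Lefschetz pair for every $s\in S$.

\begin{rem}\label{rem-lefschetz}
A morphism $f$ is a $\Pi$-equivalence if and only if $f^{-1}$ is an
equivalence between the categories of locally constant sheaves of sets.
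If two of $f$, $g$, and $g\circ f$ are $\Pi$-equivalences, then so is the
third. If $(A,B)$ and $(B,C)$ are Lefschetz pairs, then so is $(A,C)$,
as one sees directly from the definition.
\end{rem}

The next lemma is a standard form of Smale's theorem \cite{smale}.

\begin{lem}\label{lem-vietoris}
A proper surjective morphism of schemes $f\colon A\to B$ with simply
connected fibers is a $\Pi$-equivalence.
\end{lem}

\begin{proof}
The map $f$ is closed and has connected fibers. Hence the inverse image
of a connected open set is connected. It follows that
$\mathcal M\to f_*f^{-1}\mathcal M$ is an isomorphism for every locally
constant sheaf $\mathcal M$ on $B$.

Let $\mathcal L$ be a locally constant sheaf on $A$ and let $b\in B$.
Then $\mathcal L$ is constant on an open set which deformation retracts
onto $f^{-1}(b)$. This open set contains $f^{-1}(U)$ for some open
neighborhood $U$ of $b$. So $f_*\mathcal L$ is constant on $U$, and
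$f^{-1}f_*\mathcal L\to\mathcal L$ is an isomorphism over $U$.
Therefore $f_*$ is a quasi-inverse of $f^{-1}$.
\end{proof}

\begin{lem}\label{lem-excision}
Let $f\colon A'\to A$ be a morphism of complete schemes, let
$B\subset A$ be a closed subset, and put $B'=f^{-1}(B)$. Assume that
$f\colon A'\setminus B'\to A\setminus B$ is bijective.
\begin{itemize}
\item[(1)] If $B'\to A'$ is a $\Pi$-equivalence, then so is $B\to A$.
\item[(2)] If $(A',B')$ is a Lefschetz pair, then so is $(A,B)$.
\end{itemize}
\end{lem}

\begin{proof}
The natural map $A'\sqcup_{B'}B\to A$ is a continuous bijection from a
compact space to a Hausdorff space. So it is a homeomorphism. Since
$B'\to A'$ is a cofibration, $A$ is the homotopy push-out of
$A'\leftarrow B'\to B$. By the van Kampen theorem, a locally constant
sheaf on $A$ is the same as a locally constant sheaf on $A'$, a locally
constant sheaf on $B$, and an isomorphism between their pull-backs to
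$B'$. This gives (1).

In (2), we write $A'=A'_1\sqcup A'_2$, where $A'_2$ is the union of the
connected components which do not meet $B'$. Then
$A=(A'_1\sqcup_{B'}B)\sqcup A'_2$. The components of $A'_2$ are simply
connected, and (1) applies to $A'_1$.
\end{proof}

It is important for us that Lemma \ref{lem-excision} requires nothing
of the fibers of $f$ over $B$.

\section{On strata of quasi-log schemes}\label{sec4}

Quasi-log schemes were introduced by Ambro \cite{ambro}. We follow
\cite[Chapter 6]{fujino-foundations}.

\begin{defn}[Quasi-log schemes]\label{def-qlog}
The data of a {\em{quasi-log scheme}} $[X,\omega]$ are a scheme $X$, an
$\mathbb R$-line bundle $\omega$, a closed subscheme
$X_{-\infty}\subsetneq X$, and a proper morphism $f\colon(Y,B_Y)\to X$,
where $(Y,B_Y)$ is a globally embedded simple normal crossing pair. One
requires that $f^*\omega\sim_{\mathbb R}K_Y+B_Y$ and that pulling back
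functions identifies the ideal sheaf of $X_{-\infty}$ with
$$
f_*\mathcal O_Y(\lceil-(B_Y^{<1})\rceil-\lfloor B_Y^{>1}\rfloor).
$$
A {\em{qlc stratum}} is the image of a stratum of $(Y,B_Y)$, provided
that this image does not lie in $X_{-\infty}$. If
$X_{-\infty}=\emptyset$, then $[X,\omega]$ is a {\em{quasi-log canonical
pair}}.

We call a closed subset of $X$ {\em{admissible}} if it is the union of
$X_{-\infty}$ and a possibly empty collection of qlc strata. For a qlc
stratum $C$, we denote by $\partial C$ the union of $C\cap X_{-\infty}$
and all qlc strata strictly contained in $C$.
\end{defn}

The set $X$ itself is admissible. An lc pair $(X,\Delta)$ gives a
quasi-log canonical pair $[X,K_X+\Delta]$ whose qlc strata are the lc
strata of $(X,\Delta)$. A quasi-projective semi-log canonical pair also
gives a quasi-log canonical pair (\cite[Theorem 1.2]{fujino-slc}).
Beyond this, we only use the following known facts.

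\begin{thm}[Ambro, Fujino]\label{thm-strata}
Let $[X,\omega]$ be a quasi-log scheme, let $V$ be an admissible subset,
and let $C$ be a qlc stratum with normalization $\nu\colon C^\nu\to C$.
\begin{itemize}
\item[(1)] If $C\not\subset V$, then $C\cap V\subset\partial C$.
\item[(2)] The morphism $\nu$ is an isomorphism over
$C\setminus\partial C$.
\item[(3)] If $C$ is quasi-projective and $H$ is an ample
$\mathbb R$-divisor on $C^\nu$, then there is an effective
$\mathbb R$-divisor $\Delta_C$ on $C^\nu$ such that
$$
K_{C^\nu}+\Delta_C\sim_{\mathbb R}\nu^*\omega+H\quad\text{and}\quad
\Nklt(C^\nu,\Delta_C)=\nu^{-1}(\partial C).
$$
\item[(4)] Assume that $X_{-\infty}=\emptyset$. Let
$\varphi\colon X\to Z$ be a projective morphism such that
$\varphi_*\mathcal O_X\simeq\mathcal O_Z$ and $-\omega$ is
$\varphi$-ample. Then $V\to\varphi(V)$ has connected fibers.
\end{itemize}
\end{thm}

\begin{proof}
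On $X\setminus X_{-\infty}$, the intersection of two qlc strata is a
union of qlc strata (\cite[Theorem 6.3.11]{fujino-foundations}). This
gives (1).

By adjunction (\cite[Theorem 6.3.5 (i)]{fujino-foundations}) applied to
$C\cup X_{-\infty}$ and by \cite[Lemma 4.20]{fujino-mori},
$[C,\omega|_C]$ is a quasi-log scheme. Its non-qlc locus is
$C\cap X_{-\infty}$ as a set, and its qlc strata are those of
$[X,\omega]$ which lie in $C$. So $\Nqklt(C,\omega|_C)=\partial C$ in
the notation of \cite{fujino-mori}. By \cite[Theorem 1.9]{fujino-mori},
$[C^\nu,\nu^*\omega]$ is a quasi-log scheme such that
$\Nqklt(C^\nu,\nu^*\omega)=\nu^{-1}(\partial C)$ and
$$
\nu_*\mathcal I_{\Nqklt(C^\nu,\nu^*\omega)}
=\mathcal I_{\Nqklt(C,\omega|_C)}.
$$
The last equality gives (2). Assertion (3) is
\cite[Theorem 1.10]{fujino-mori} for $[C^\nu,\nu^*\omega]$.

In (4), we have $R^1\varphi_*\mathcal I_V=0$ by
\cite[Theorem 6.3.5 (ii)]{fujino-foundations}. Hence
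$\mathcal O_Z\to\varphi_*\mathcal O_V$ is surjective, and the assertion
follows from the Stein factorization of $V\to Z$.
\end{proof}

The following lemma carries Theorem \ref{thm-big} over to quasi-log
schemes. Compare the proof of \cite[Theorem 2.7]{fujino-liu}.

\begin{lem}\label{lem-attach}
Assume that Theorem \ref{thm-big} holds in weight less than $w$. Let
$[X,\omega]$ be a quasi-log scheme and let $\pi\colon X\to S$ be a
projective morphism such that $-\omega$ is $\pi$-ample. Let
$V'\subset V$ be admissible subsets such that $w(C/S)<w$ for every qlc
stratum $C\subset V$. Then $(V_s,V'_s)$ is a Lefschetz pair for every
$s\in S$.
\end{lem}

\begin{proof}
We may assume that $S$ is affine. Then $X$ is quasi-projective and
$-\omega$ is ample. We obtain $V$ from $V'$ by adding, one at a time and
in order of nondecreasing dimension, all the qlc strata which lie in $V$
but not in $V'$. By Remark \ref{rem-lefschetz}, we may therefore assume
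that $V=V'\cup C$, where $C$ is a qlc stratum with $C\not\subset V'$ and
$\partial C\subset V'$. Then $C\cap V'=\partial C$ by
Theorem \ref{thm-strata} (1).

We apply Theorem \ref{thm-strata} (3) with
$H\sim_{\mathbb R}-\frac12\nu^*\omega$. We get a pair $(C^\nu,\Delta_C)$
such that $-(K_{C^\nu}+\Delta_C)$ is ample and
$\Nklt(C^\nu,\Delta_C)=\nu^{-1}(V')$. Since $w(C^\nu/S)<w$,
Theorem \ref{thm-big} shows that
$\bigl((C^\nu)_s,\nu^{-1}(V')_s\bigr)$ is a Lefschetz pair. By
Theorem \ref{thm-strata} (2), the morphism $(C^\nu)_s\to V_s$ is
bijective over $V_s\setminus V'_s$. We conclude by
Lemma \ref{lem-excision} (2).
\end{proof}

\section{Proof of the main theorem}\label{sec5}

We first show that lc strata which lie in a fiber and meet the non-lc
locus contribute nothing to $\pi_0$ and $\pi_1$.

\begin{prop}\label{prop-key}
Let $(X,\Delta)$ be a pair, let $\pi\colon X\to S$ be a projective
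surjective morphism onto a normal affine variety such that
$-(K_X+\Delta)$ is $\pi$-nef, and let $s\in S$. Assume that
Theorem \ref{thm-big} holds in weight less than $w(X/S)$.

Let $V'\subset V$ be admissible subsets for $(X,\Delta)$, and let
$\mathcal C$ be the set of lc strata which are contained in $V$ but not
in $V'$. Assume that every $C\in\mathcal C$ is contained in $X_s$ and
meets $\Nlc(X,\Delta)$. Then $V'_s\to V_s$ is a $\Pi$-equivalence.
\end{prop}

\begin{proof}
We may assume that $V'\neq V$. If $V=X$, then $X\in\mathcal C$, and so
$S$ is a point. We put $n=\dim X$.

\begin{step}[The minimal model program]\label{step1}
We take $g\colon Y\to X$, $B$, and $G$ as in Theorem \ref{thm-lcmod},
and we fix an ample Cartier divisor $H$ on $Y$. For $C\in\mathcal C$,
let $C_Y\subset Y_s$ be its strict transform. It is a projective variety
which meets $\Supp G$ and is not contained in $\Supp G$. In particular,
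$\dim C\geq1$, and $G\cdot H^{\dim C-1}\cdot C_Y>0$ by
Remark \ref{rem-effective}. So we can fix $\lambda>0$ such that
\begin{equation}\label{eq-lambda}
(\lambda H-G)\cdot H^{\dim C-1}\cdot C_Y<0
\quad\text{for every $C\in\mathcal C$}.
\end{equation}
The divisor $\lambda H-g^*(K_X+\Delta)$ is ample because $S$ is affine
and $-(K_X+\Delta)$ is $\pi$-nef. We take $\mu\gg0$ and general
effective $\mathbb R$-divisors
$$
A\sim_{\mathbb R}\lambda H-g^*(K_X+\Delta)\quad\text{and}\quad
A'\sim_{\mathbb R}\mu H
$$
such that $(Y,B+A+A')$ is lc and $K_Y+B+A+A'$ is nef over $S$. We put
$\Theta=B+A$ and run the program of Theorem \ref{thm-mmp}. Let $G_i$ and
$H_i$ be the push-forwards of $G$ and $H$ to $Y_i$. Then
\begin{equation}\label{eq-class}
K_{Y_i}+\Theta_i\sim_{\mathbb R}\lambda H_i-G_i
\quad\text{and}\quad A'_i\sim_{\mathbb R}\mu H_i.
\end{equation}
Since $\varphi_i^+$ is small, \eqref{eq-scaling} gives
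$K_{Y_{i+1}}+\Theta_{i+1}+\tau_iA'_{i+1}
\sim_{\mathbb R}(\varphi_i^+)^*D_i$. Hence all the divisors $H_i$ and
$G_i$ are $\mathbb R$-Cartier. Moreover, $H_i$ is $\varphi_i$-ample and
$-H_{i+1}$ is $\varphi_i^+$-ample for $i<l$. By \eqref{eq-class}, we
obtain:
\begin{equation}\label{eq-sign}
\text{$G_i$ is $\varphi_i$-ample and $-G_{i+1}$ is $\varphi_i^+$-ample}.
\end{equation}
\end{step}

\begin{step}[The transforms of $V$ and $V'$]\label{step2}
We put $E_i=\Supp G_i$ and $U_i=Y_i\setminus E_i$. For $i<l$, we put
$T_i=\varphi_i(E_i)$.

\begin{claim}
The morphisms $\varphi_i$ and $\varphi_i^+$ are isomorphisms over
$Z_i\setminus T_i$, and $E_{i+1}=(\varphi_i^+)^{-1}(T_i)$.
\end{claim}

\begin{proof}[Proof of Claim]
By \eqref{eq-sign}, every curve contracted by $\varphi_i$ meets $E_i$,
and every curve contracted by $\varphi_i^+$ lies in $E_{i+1}$. We also
have
$$
\varphi_i^+(E_{i+1})=\Supp\varphi_{i*}G_i\subset T_i.
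$$
Thus both morphisms are finite over $Z_i\setminus T_i$. They are
isomorphisms there because $Z_i$ is normal.

It remains to show that $z=\varphi_i^+(y)\notin T_i$ for every
$y\in U_{i+1}$. No curve through $y$ is contracted by $\varphi_i^+$.
By Zariski's main theorem, $\varphi_i^+$ is an isomorphism over a
neighborhood of $z$. So $\varphi_{i*}G_i=0$ near $z$. Since $G_i$ is
$\varphi_i$-nef, the negativity lemma (\cite[Lemma 3.39]{kollar-mori})
shows that $G_i\leq0$ over a neighborhood of $z$. As $G_i$ is effective,
this means that $z\notin T_i$.
\end{proof}

By the Claim, we may regard $U_{i+1}\simeq Z_i\setminus T_i$ as an open
subset of $U_i$. So we have
$$
U_l\subset\cdots\subset U_1\subset U_0\simeq X\setminus\Nlc(X,\Delta).
$$
We define subsets of $Y_i$ by
$$
V_i=E_i\cup(V\cap U_i)\quad\text{and}\quad V'_i=E_i\cup(V'\cap U_i).
$$
Then $V_0=g^{-1}(V)$ and $V'_0=g^{-1}(V')$, and the Claim gives
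\begin{equation}\label{eq-transform}
V_{i+1}=(\varphi_i^+)^{-1}(\varphi_i(V_i))\quad\text{and}\quad
V'_{i+1}=(\varphi_i^+)^{-1}(\varphi_i(V'_i)).
\end{equation}
In particular, $V_i$ and $V'_i$ are closed. They are unions of lc strata
of $(Y_i,\Theta_i)$. Indeed, each component of $E_i$ has coefficient one
in $\Theta_i$. Furthermore, $\Theta_i|_{U_i}=(\Delta+A)|_{U_i}$ and
$(Y_i,\Theta_i)$ is lc. So, if an lc stratum $C$ of $(X,\Delta)$ meets
$U_i$, then the closure of $C\cap U_i$ in $Y_i$ is an lc stratum of
$(Y_i,\Theta_i)$.
\end{step}

\begin{step}[Contractions]\label{step3}
Let $\varphi\colon Y_i\to Z$ be either $\varphi_i$ with $i<l$, or the
contraction in Theorem \ref{thm-mmp} (2) with $i=l$. Let $W$ be $V_i$
or $V'_i$. In this step, we show that $W_s\to\varphi(W)_s$ is a
$\Pi$-equivalence.

By Lemma \ref{lem-vietoris}, it suffices to see that
$W_z=W\cap\varphi^{-1}(z)$ is simply connected for every
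$z\in\varphi(W)$. If $W=Y_i$ and $Z$ is a point, then this is
Theorem \ref{thm-fujita}. Assume that we are not in this case, and let
$C\subset W$ be an lc stratum of $(Y_i,\Theta_i)$. If $C\neq Y_i$, then
$$
w(C/Z)\leq2n-2<w(X/S).
$$
If $C=Y_i$, then $\dim Z>0$ and $V=X$. So $S$ is a point, and
$$
w(C/Z)=2n-1<2n=w(X/S).
$$
Hence we can apply Lemma \ref{lem-attach} to $[Y_i,K_{Y_i}+\Theta_i]$,
to the morphism $\varphi$, and to the admissible subsets
$\emptyset\subset W$. It shows that every connected component of $W_z$
is simply connected. Finally, $W_z$ is connected by
Theorem \ref{thm-strata} (4).
\end{step}

\begin{step}[The last model]\label{step4}
We show that $(V'_l)_s\to(V_l)_s$ is a $\Pi$-equivalence.

First, assume that $K_{Y_l}+\Theta_l$ is nef over $S$. We check that no
$C\in\mathcal C$ meets $U_l$. Let $\widetilde Y$ be the normalization of
the graph of $Y\dashrightarrow Y_l$, with projections
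$p\colon\widetilde Y\to Y$ and $q\colon\widetilde Y\to Y_l$. Both are
isomorphisms over $U_l$. Since discrepancies do not decrease, we can
write
$$
p^*(K_Y+\Theta)=q^*(K_{Y_l}+\Theta_l)+R,
$$
where $R$ is an effective $\mathbb R$-Cartier $\mathbb R$-divisor which
is zero over $U_l$. Suppose that $C\in\mathcal C$ meets $U_l$. Let
$d=\dim C$ and let $\widetilde C$ be the closure of $C\cap U_l$ in
$\widetilde Y$. It lies over $s$, it maps birationally onto $C_Y$, and
it is not contained in $\Supp R$. By \eqref{eq-class}, we get
$$
(\lambda H-G)\cdot H^{d-1}\cdot C_Y
=\bigl(q^*(K_{Y_l}+\Theta_l)+R\bigr)\cdot(p^*H)^{d-1}\cdot\widetilde C
\geq0.
$$
This contradicts \eqref{eq-lambda}. Therefore $V_l=V'_l$ in this case.

Next, assume that we have $\varphi\colon Y_l\to Z$ as in
Theorem \ref{thm-mmp} (2). We take a curve $\Gamma$ in a fiber of
$\varphi$ with $\Gamma\not\subset\Supp A'_l$. Then
$H_l\cdot\Gamma\geq0$, and so $G_l\cdot\Gamma>0$ by \eqref{eq-class}.
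Since $\rho(Y_l/Z)=1$, the divisor $G_l$ is positive on every curve
contracted by $\varphi$. All fibers of $\varphi$ have positive
dimension. Thus $\varphi(E_l)=Z$, and consequently
$\varphi(V'_l)=\varphi(V_l)=Z$. By Step \ref{step3}, both
$(V'_l)_s\to Z_s$ and $(V_l)_s\to Z_s$ are $\Pi$-equivalences. So the
same is true for $(V'_l)_s\to(V_l)_s$.
\end{step}

\begin{step}[Going back to $X$]\label{step5}
For $i<l$, we consider the commutative diagram
$$
\xymatrix{
(V'_i)_s\ar[r]^-{\varphi_i}\ar[d]&\varphi_i(V'_i)_s\ar[d]
&(V'_{i+1})_s\ar[l]_-{\varphi_i^+}\ar[d]\\
(V_i)_s\ar[r]^-{\varphi_i}&\varphi_i(V_i)_s
&(V_{i+1})_s.\ar[l]_-{\varphi_i^+}
}
$$
Assume that the right vertical arrow is a $\Pi$-equivalence. We have
$T_i\subset\varphi_i(V'_i)$. So, by \eqref{eq-transform} and the Claim,
Lemma \ref{lem-excision} (1) applies to the right square. Hence the
middle vertical arrow is a $\Pi$-equivalence. The horizontal arrows of
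the left square are $\Pi$-equivalences by Step \ref{step3}. Therefore
the left vertical arrow is a $\Pi$-equivalence.

By Step \ref{step4} and descending induction on $i$, we see that
$g^{-1}(V')_s\to g^{-1}(V)_s$ is a $\Pi$-equivalence. The morphism $g$
is an isomorphism over $X\setminus V'$. One more application of
Lemma \ref{lem-excision} (1) shows that $V'_s\to V_s$ is a
$\Pi$-equivalence.
\end{step}
This completes the proof.
\end{proof}

Note that Step \ref{step5} uses no information on the fibers of
$\varphi_i^+$. For log canonical flips, these fibers need not be simply
connected (Example \ref{ex-flip}).

The next lemma lets us exhaust a fiber by lc centers.

\begin{lem}\label{lem-exhaust}
Let $(X,\Delta)$ be a pair, let $\pi\colon X\to S$ be a projective
surjective morphism onto an affine variety with $\dim S>0$, and let
$s\in S$. Then there are $\mathbb R$-divisors
$\Delta=\Delta_0\leq\Delta_1\leq\cdots\leq\Delta_m$ with the following
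properties, where $N_j=\Nlc(X,\Delta_j)$.
\begin{itemize}
\item[(1)] $K_X+\Delta_j\sim_{\mathbb R}K_X+\Delta$ for every $j$, and
$X_s\subset N_m$.
\item[(2)] For $j<m$, the set $N_{j+1}$ is the union of $N_j$ and all
the lc strata of $(X,\Delta_j)$ contained in $X_s$.
\item[(3)] If $V$ is admissible for $(X,\Delta)$, then $V\cup N_j$ is
admissible for $(X,\Delta_j)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $s$. We take a log resolution
$\sigma\colon\widetilde X\to X$ of $(X,\Delta)$ and
$\mathfrak m\mathcal O_X$, and we write
$$
K_{\widetilde X}+\widetilde\Delta=\sigma^*(K_X+\Delta)
\quad\text{and}\quad
\mathfrak m\mathcal O_{\widetilde X}=\mathcal O_{\widetilde X}(-E).
$$
Then $\Supp E=\sigma^{-1}(X_s)$. We choose a positive integer $k$ such
that every component of $E$ has coefficient greater than one in
$\widetilde\Delta+kE$. Let $f_1,\ldots,f_k$ be general elements of a
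finite-dimensional vector space which generates $\mathfrak m$, and put
$$
D=\frac1k\sum_{i=1}^k\operatorname{div}(\pi^*f_i).
$$
Then $\sigma^*D=E+\frac1k\sum_iM_i$, where the $M_i$ are general members
of a free linear system. By Bertini's theorem, the $M_i$ are smooth,
they have no common components with each other or with
$\Supp\widetilde\Delta\cup\Supp E$, and all these divisors together have
simple normal crossings. Hence
\begin{equation}\label{eq-nlc}
\Nlc(X,\Delta+tD)=\sigma\bigl(\Supp(\widetilde\Delta+tE)^{>1}\bigr)
\quad\text{for $0\leq t\leq k$}.
\end{equation}
We take a sequence $0=t_0<t_1<\cdots<t_m=k$ which contains every
$t\in[0,k]$ such that some component of $E$ has coefficient one in
$\widetilde\Delta+tE$. We put $\Delta_j=\Delta+t_jD$. Then (1) holds.

Let $P$ be a prime divisor on $\widetilde X$ whose coefficient in
$\widetilde\Delta+tE$ is at most one for $t=t_j$ and greater than one
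for $t=t_{j+1}$. Then $P$ is a component of $E$, and its coefficient for
$t=t_j$ is exactly one. So $\sigma(P)\subset X_s$, and $\sigma(P)$ either
lies in $N_j$ or is an lc center of $(X,\Delta_j)$. By \eqref{eq-nlc},
this gives one inclusion in (2). Conversely, let $C\subset X_s$ be an lc
stratum of $(X,\Delta_j)$. Since $\dim S>0$, it is the center of some
prime divisor $P$ over $X$ with $a(P,X,\Delta_j)=-1$. Since
$C\subset\Supp D$, we have $a(P,X,\Delta_{j+1})<-1$. Thus
$C\subset N_{j+1}$. This proves (2).

Finally, $a(P,X,\Delta_j)\leq a(P,X,\Delta)$ for every $P$. So
$N_0\subset N_j$, and an lc stratum of $(X,\Delta)$ either lies in $N_j$
or is an lc stratum of $(X,\Delta_j)$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-big}]
We use induction on $w=w(X/S)$. If $w=0$, then $X$ is a point and both
theorems are trivial. Let $w>0$, and assume that Theorem \ref{thm-big}
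holds in weight less than $w$. We take the Stein factorization and
shrink the base. So, in both theorems, we may assume that $S$ is a
normal affine variety, that $\pi_*\mathcal O_X\simeq\mathcal O_S$, and
that $F=X_s$ for some $s\in S$.

\setcounter{step}{0}
\begin{step}[Theorem \ref{thm-main} in weight $w$]\label{stepA}
If $\dim S>0$, then we take $\Delta_j$ and $N_j$ as in
Lemma \ref{lem-exhaust}. If $S$ is a point, then we put $m=1$,
$\Delta_0=\Delta$, $N_0=\Nlc(X,\Delta)$, and $N_1=X$. In either case,
$(N_m)_s=F$, and properties (2) and (3) of Lemma \ref{lem-exhaust} hold
for $j<m$. By assumption, $(N_0)_s\neq\emptyset$.

We prove the following for $j=m-1,\ldots,0$ by descending induction.
\begin{itemize}
\item[$(*)_j$] The set $(N_j)_s$ is connected, and every lc stratum of
$(X,\Delta_j)$ contained in $F$ meets $N_j$.
\end{itemize}
We know that $(N_{j+1})_s$ is connected, either by $(*)_{j+1}$ or
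because it is $F$. Let $W$ be the union of the lc strata of
$(X,\Delta_j)$ which are contained in $F$ and are disjoint from $N_j$.
Then $N_j\cup W\subset N_{j+1}$ are admissible for $(X,\Delta_j)$. An lc
stratum of $(X,\Delta_j)$ which is contained in $N_{j+1}$ but not in
$N_j\cup W$ lies in $F$ and meets $N_j$. By Proposition \ref{prop-key},
the inclusion
$$
(N_j)_s\sqcup W\to(N_{j+1})_s
$$
is a $\Pi$-equivalence. So the left-hand side is connected. Since
$(N_j)_s$ contains $(N_0)_s\neq\emptyset$, we get $W=\emptyset$. This
proves $(*)_j$.

By $(*)_j$, Proposition \ref{prop-key} also applies to $(X,\Delta_j)$
and the admissible subsets $V\cup N_j\subset V\cup N_{j+1}$. Therefore
every inclusion in the chain
$$
V\cap F=(V\cup N_0)_s\subset(V\cup N_1)_s\subset\cdots
\subset(V\cup N_m)_s=F
$$
is a $\Pi$-equivalence. This proves Theorem \ref{thm-main} in weight
$w$.
\end{step}

\begin{step}[Theorem \ref{thm-big} in weight $w$]\label{stepB}
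By Kodaira's lemma, we can write $-(K_X+\Delta)\sim_{\mathbb R}A+E$,
where $A$ is ample and $E$ is effective and $\mathbb R$-Cartier. We
replace $\Delta$ with $\Delta+\varepsilon E$ for $0<\varepsilon\ll1$.
By Lemma \ref{lem-perturb}, this does not change the non-klt locus. So we
may assume that $-(K_X+\Delta)$ is ample.

Assume that $F$ meets $\Nklt(X,\Delta)$. Since $X$ is quasi-projective,
there is an effective Cartier divisor $D$ whose support contains
$\Nklt(X,\Delta)$. For $0<\varepsilon\ll1$, the divisor
$-(K_X+\Delta+\varepsilon D)$ is ample, and
$\Nlc(X,\Delta+\varepsilon D)=\Nklt(X,\Delta)$ by
Lemma \ref{lem-perturb}. So (i) follows from Step \ref{stepA}.

Assume that $F$ does not meet $\Nklt(X,\Delta)$. After shrinking $S$, we
may assume that $(X,\Delta)$ is klt. If $S$ is a point, then (ii)
follows from Theorem \ref{thm-fujita}. Otherwise, we take $\Delta_j$ and
$N_j$ as in Lemma \ref{lem-exhaust}. Let $j$ be the largest index with
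$N_j=\emptyset$. Then $j<m$, the pair $(X,\Delta_j)$ is lc, and
$N_{j+1}$ is a nonempty union of lc centers of $(X,\Delta_j)$ contained
in $F$. Every lc stratum $C\subset N_{j+1}$ satisfies
$w(C/S)\leq2\dim X-2<w$. We apply Lemma \ref{lem-attach} to
$[X,K_X+\Delta_j]$ and $\emptyset\subset N_{j+1}$. It shows that every
connected component of $N_{j+1}$ is simply connected. By
Step \ref{stepA} for $(X,\Delta_{j+1})$, the inclusion $N_{j+1}\to F$ is
a $\Pi$-equivalence. Hence $F$ is simply connected.
\end{step}
This completes the induction.
\end{proof}

\section{Applications and examples}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm-qlog}]
Theorem \ref{thm-big} is now available in every weight. By
Lemma \ref{lem-attach}, $(X_s,V_s)$ is a Lefschetz pair for every
admissible $V$ and every $s\in S$. This gives (i). We get (ii) by taking
$V=X_{-\infty}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-contraction}]
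The assertion on the fibers is local on $S$. Over an affine open subset
of $S$, the scheme $X$ is quasi-projective. So, in each case, we have a
quasi-log canonical pair there. The fibers are simply connected by
Theorem \ref{thm-qlog} (ii). Then $\pi_1(X)\simeq\pi_1(S)$ by
Lemma \ref{lem-vietoris}.
\end{proof}

In the next three corollaries, no bigness is assumed. The first two are
immediate from Theorem \ref{thm-main} with $S$ a point.

\begin{cor}\label{cor-divisor}
Let $X$ be a smooth projective variety and let $D$ be an effective
divisor with integer coefficients such that $-(K_X+D)$ is nef, for
example $D\in|-K_X|$. If $(X,D)$ is not lc, then $\Supp D$ is connected
and $\pi_1(\Supp D)\simeq\pi_1(X)$.
\end{cor}

\begin{cor}\label{cor-point}
Let $(X,\Delta)$ be a projective pair such that $-(K_X+\Delta)$ is nef.
If $\Nlc(X,\Delta)$ is finite and nonempty, then it is a single point and
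$X$ is simply connected.
\end{cor}

\begin{cor}\label{cor-vertical}
Let $(X,\Delta)$ be a pair and let $\pi\colon X\to S$ be a projective
surjective morphism with connected fibers onto a variety. Assume that
$-(K_X+\Delta)$ is $\pi$-nef and that $\Nklt(X,\Delta)$ does not dominate
$S$. Then $\Nklt(X,\Delta)_s\to X_s$ is a $\Pi$-equivalence for every
$s\in\pi(\Nklt(X,\Delta))$.
\end{cor}

\begin{proof}
We may assume that $S$ is affine. Let $f$ be a nonzero regular function
on $S$ which vanishes on $\pi(\Nklt(X,\Delta))$. By
Lemma \ref{lem-perturb}, it suffices to apply Theorem \ref{thm-main} to
$(X,\Delta+\varepsilon\operatorname{div}(\pi^*f))$ with
$0<\varepsilon\ll1$.
\end{proof}

\begin{ex}[Degenerations of Calabi--Yau varieties]\label{ex-cy}
Let $\pi\colon X\to S$ be a projective surjective morphism with
connected fibers from a klt variety onto a smooth curve such that $K_X$
is numerically trivial over $S$. Let $c$ be the log canonical threshold
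of a fiber $\pi^*s$. By Corollary \ref{cor-vertical}, the fiber has the
same fundamental group as the union of the lc centers of $(X,c\pi^*s)$.
For Kodaira's fibers of types II, III, and IV, this union is a point.
For type $\mathrm I_0^*$, it is the central rational curve.
\end{ex}

The following two examples show that Theorem \ref{thm-main} is sharp.

\begin{ex}\label{ex-hyp}
Let $C\subset\mathbb P^2$ be a smooth cubic. The pair $(\mathbb P^2,C)$
is lc, $K_{\mathbb P^2}+C\sim0$, and the non-klt locus $C$ is not simply
connected. So it is not enough to assume that $F$ meets the non-klt
locus. For $\varepsilon>0$, we have
$\Nlc(\mathbb P^2,(1+\varepsilon)C)=C$. So the theorem fails as soon as
$-(K_X+\Delta)$ is allowed to be slightly negative.
\end{ex}

\begin{ex}\label{ex-pi2}
Let $Q\subset\mathbb P^3$ be a smooth quadric, and let
$L_1,L_2,L_3\subset\mathbb P^2$ be distinct lines through a point $P$.
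The pairs $(\mathbb P^3,\frac32Q)$ and
$(\mathbb P^2,\frac34(L_1+L_2+L_3))$ have anti-ample log canonical
divisors. Their non-lc loci are $Q$ and $P$, respectively. The induced
map on $\pi_2$ is not injective in the first case and is not surjective
in the second case.
\end{ex}

By Corollary \ref{cor-contraction}, every extremal contraction in the
minimal model program for lc pairs preserves the fundamental group.
The other half of a flip need not do so.

\begin{ex}[A log canonical flip]\label{ex-flip}
Let $L$ be a line bundle of degree three on an elliptic curve $E$. Let
$T$ be the total space of $(L\boxtimes\mathcal O_{\mathbb P^1}(1))^{-1}$
on $E\times\mathbb P^1$, with zero section $T_0$. By contracting $T_0$
to a point, we get the affine cone $Z$ over $E\times\mathbb P^1$. By
contracting $T_0$ onto its two factors, we get small modifications
\begin{align*}
Y&=\Spec_{\mathbb P^1}\bigoplus_{m\geq0}H^0(E,L^{\otimes m})\otimes
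\mathcal O_{\mathbb P^1}(m),\\
Y^+&=\Spec_E\bigoplus_{m\geq0}L^{\otimes m}\otimes
H^0(\mathbb P^1,\mathcal O_{\mathbb P^1}(m))
\end{align*}
of $Z$ whose exceptional curves are $\mathbb P^1$ and $E$, respectively.
The variety $Y$ is a bundle over $\mathbb P^1$ whose fiber is the affine
cone over a plane cubic. So $Y$ is Gorenstein and lc, and $K_Y$ pulls
back to $K_T+T_0$. By adjunction on $T_0$, we get
$K_Y\cdot\mathbb P^1=-2$. The variety $Y^+$ is the total space of
$L^{-1}\oplus L^{-1}$, and so $K_{Y^+}\cdot E=6$. Thus
$Y\dashrightarrow Y^+$ is a $K_Y$-flip. Each side deformation retracts
onto its exceptional curve. Therefore $\pi_1(Y)=\{1\}$ and
$\pi_1(Y^+)\simeq\mathbb Z^2$.
\end{ex}

\section{Appendix:~Nadel's multiplier ideal subschemes}\label{sec7}

We deduce Corollary \ref{cor-nadel} from Theorem \ref{thm-big} by
Demailly's approximation method.

\begin{proof}[Proof of Corollary \ref{cor-nadel}]
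We write $h=e^{-2\phi}$ locally. For $x\in X$, let $\lambda_x$ be the
Arnold multiplicity of $\phi$ at $x$, that is, the inverse of the
supremum of all $c$ such that $e^{-2c\phi}$ is integrable near $x$. For
$a>0$, the set
$$
V(a)=\{x\in X\mid\lambda_x\geq a\}
$$
is Zariski closed, since it is the intersection of the zero sets of the
coherent ideal sheaves $\mathcal J(c\phi)$ with $c>1/a$. By the openness
theorem (\cite{berndtsson}), $e^{-2\phi}$ is integrable near $x$ if and
only if $\lambda_x<1$. So $V=V(1)=\bigcap_{a<1}V(a)$. Since $X$ is
noetherian, $V=V(1/(1+\delta))$ for every sufficiently small $\delta>0$.

We take an ample $\mathbb Q$-divisor $A$ which is so small that
$L=-K_X-A$ has a singular metric with semipositive curvature and with
the same singularities as $h$. We fix a rational number $\delta>0$ such
that $V=V(1/(1+\delta))$ and $\delta K_X+(1+\delta)A$ is ample. Let $H$
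be a very ample divisor and put $P=K_X+(\dim X+1)H$. For a large and
divisible integer $m$, we put $\mathfrak a_m=\mathcal J(m\phi)$. By the
Nadel vanishing theorem and Castelnuovo--Mumford regularity,
$\mathcal O_X(mL+P)\otimes\mathfrak a_m$ is globally generated. Let $D_m$
be the divisor of a general section, and put
$\Delta=\frac{1+\delta}mD_m$. Then
$$
-(K_X+\Delta)\sim_{\mathbb Q}\delta K_X+(1+\delta)A-\frac{1+\delta}mP
$$
is ample for $m\gg0$.

Since $(1+\delta)/m<1$, the multiplier ideal of $\Delta$ is that of
$\mathfrak a_m^{(1+\delta)/m}$ (\cite[Proposition 9.2.26]{lazarsfeld}).
Let $\lambda_x(\mathfrak a_m)$ be the inverse of the log canonical
threshold of $\mathfrak a_m$ at $x$. Then
$$
\Nklt(X,\Delta)=\Bigl\{x\in X\Bigm|\frac1m\lambda_x(\mathfrak a_m)
\geq\frac1{1+\delta}\Bigr\}.
$$
By \cite[Theorem 4.2]{demailly-kollar}, we have
$\lambda_x-\frac1m\leq\frac1m\lambda_x(\mathfrak a_m)\leq\lambda_x$.
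Hence, once $1-\frac1m\geq\frac1{1+\delta}$, we get
$$
V(1)\subset\Nklt(X,\Delta)\subset V(1/(1+\delta)).
$$
This means that $\Nklt(X,\Delta)=V$. So Theorem \ref{thm-big} (i) gives
the first assertion. The last assertion follows because Fano manifolds
are simply connected.
\end{proof}

\end{document}
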